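\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\minus{\smallsetminus}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Gluing non-fibered knot complements and left-orderable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a knot in the $3$-sphere is fibered if its peripheral subgroup is cofinal in every left order of the knot group. This is an order-theoretic counterpart of the theorem of Ghiggini and Ni on L-space knots. We deduce that gluing the exteriors of two non-fibered hyperbolic knots, by any homeomorphism, produces a manifold with left-orderable fundamental group, as the L-space conjecture predicts. The proof uses sutured hierarchies for manifolds with mirrors.
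\end{abstract}

\maketitle

\section{Introduction}

A nontrivial group is \emph{left-orderable} if it has a linear order invariant under left multiplication. An \emph{L-space} is a rational homology sphere $Y$ with $\dim\widehat{HF}(Y)=|H_1(Y;\Z)|$. Boyer, Gordon, and Watson \cite{BGW} proposed that the first notion characterizes the second:

\begin{conj}\label{conj:L}
An irreducible rational homology sphere is an L-space if and only if its fundamental group is not left-orderable.
\end{conj}

For manifolds containing an incompressible torus, the Floer-theoretic side is well understood. Hedden and Levine \cite{HL} showed that a splice of two nontrivial knot complements in $S^3$ is never an L-space. Eftekhary \cite{Eft} and Hanselman, Rasmussen, and Watson \cite{HRW} extended this to all toroidal integer homology spheres. The latter authors also treated arbitrary gluings: a union of two nontrivial knot exteriors is an L-space exactly when every slope is interior to the set of L-space filling slopes of one side or the other. By work of Ghiggini \cite{Ghi} and Ni \cite{Ni}, a non-fibered knot in $S^3$ has no L-space slope but the meridian. Conjecture \ref{conj:L} therefore implies the following.

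\begin{conj}\label{conj:glue}
If $Y$ is obtained by gluing the exteriors of two nontrivial knots in $S^3$, at least one of which is not fibered, then $\pi_1(Y)$ is left-orderable.
\end{conj}

\noindent Boyer, Gordon, and Hu \cite{BGH} proved left-orderability for splices, and more generally for gluings that match certain distinguished slopes on the two sides. Here we remove all restrictions on the gluing map when both knots are hyperbolic and non-fibered.

For a knot $K$ in an integer homology sphere, write $X_K$ for the exterior, $G_K=\pi_1(X_K)$ for the knot group, and $P_K=\langle\mu,\lambda\rangle$ for the peripheral subgroup.

\begin{thm}\label{thm:main}
Let $K_1$ and $K_2$ be non-fibered hyperbolic knots in integer homology spheres. For every homeomorphism $h\colon\partial X_{K_1}\to\partial X_{K_2}$, the group $\pi_1(X_{K_1}\cup_h X_{K_2})$ is left-orderable.
\end{thm}

This follows from a statement about a single knot. A subgroup of an ordered group is \emph{convex} if it contains every element lying between two of its elements.

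\begin{thm}\label{thm:convex}
Let $K$ be a non-fibered knot with irreducible exterior in an integer homology sphere. Then $G_K$ has a left order in which $P_K$ lies in a proper convex subgroup. If $K$ is hyperbolic, the order can be chosen so that $P_K$ itself is convex.
\end{thm}

\noindent In the language of Boyer and Clay, such an order is not \emph{boundary-cofinal}, so every slope on $\partial X_K$ is weakly order-detected \cite[Theorem 1.7]{BC}. Thus a knot with an undetected slope is fibered, just as a knot with an interval of L-space slopes is. There is also a geometric consequence:

\begin{cor}\label{cor:tri}
The complement of a non-fibered hyperbolic knot in an integer homology sphere has a triangulation by geodesic ideal tetrahedra of positive volume.
\end{cor}

The strategy is as follows. The lifts of a minimal genus Seifert surface are dual to a tree on which $G_K$ acts, and $P_K$ fixes an end of this tree. The whole group fixes that end only if $K$ is fibered. We show that the tree has an invariant planar structure, which gives an action on a circularly ordered set. Since $X_K$ is a homology circle, this lifts to an action on a linearly ordered set in which $P_K$ still has a fixed point.

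Most of the work goes into the planar structure. We need an invariant circular order on the lifts of the Seifert surface that bound a given complementary region. In Section \ref{sec:mirror} we construct one from a hierarchy of norm-minimizing surfaces whose boundaries are free to move along the Seifert surface. The hierarchy terminates by a volume estimate, and the balls at the end are handled by a minimax theorem for planar directed graphs.

Several ingredients are adapted from earlier work. Calegari and Dunfield \cite{CD} obtained circle actions of $3$-manifold groups from planar trees. Lifting a circle action of a knot group with a peripheral fixed point is the method of \cite{BGH}, where the action comes from a taut foliation and the longitude has nonzero translation number. The hierarchy is modeled on those of Gabai \cite{Gab}, Scharlemann \cite{Sch}, and Lackenby \cite{Lac}. Circular orders on cusps compatible with a family of surfaces were studied by Frankel, Schleimer, and Segerman \cite{FSS}, and linear orders on cusps by Hall \cite{Hall}. Proposition \ref{prop:amalgam} is in the spirit of the amalgamation theorem of Bludov and Glass \cite{BG}.

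\section{Circular orders and mirrored manifolds}\label{sec:mirror}

\subsection{Algebraic preliminaries}

A \emph{circular order} on a set $\Omega$ assigns a sign to each triple of distinct elements, so that every finite subset embeds in the oriented circle with the correct signs. An \emph{order embedding} is an injection preserving signs. A \emph{cut} of a nonempty circularly ordered set is a linear order inducing the circular order. We use three elementary facts.

\begin{enumerate}
\item[(O1)] To extend a circular order from $\Omega\ne\emptyset$ to $\Omega\sqcup D$ is the same as to assign a cut of $\Omega$ to each element of $D$, and to linearly order the elements assigned to each cut.

\item[(O2)] Suppose $\Omega=\Omega_1\cup\Omega_2$, where $\Omega_1$ and $\Omega_2$ are the two closed arcs between two distinct elements. A map on $\Omega$ that is an order embedding on each $\Omega_i$ is an order embedding.

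\item[(O3)] Choose a cut, order $\wt\Omega=\Z\times\Omega$ lexicographically, and let $z$ be the unit translation. Each automorphism of $\Omega$ lifts to an automorphism of $\wt\Omega$ commuting with $z$, uniquely up to powers of $z$. At most one lift has a fixed point. A group fixing a point of $\Omega$ has a \emph{canonical lift}, which fixes every preimage of that point.
\end{enumerate}

\begin{lemma}\label{lem:planar}
Let $T$ be a tree with a circular order on the edges at each vertex. Then the set of oriented edges and ends of $T$ has a canonical circular order. It restricts to the given order on the edges leaving each vertex.
\end{lemma}

\begin{proof}
Finitely many edges and ends span a finite tree with rays attached. This has a unique proper embedding in the open disk, up to isotopy, that respects the orders at the vertices. A walk around it passes each oriented edge and each end once. The resulting order is unchanged when the subtree is enlarged.
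\end{proof}

If $G/H$ has a $G$-invariant linear order and $H$ has a left order, the two combine lexicographically to a left order on $G$ in which $H$ is convex. Antol\'in, Dicks, and \v{S}uni\'c give the following criterion.

\begin{theorem}[\cite{ADS}]\label{thm:ADS}
Let $H\le G$. Suppose that for every finite subset $F\subset G$ not contained in $H$, there is a nonzero homomorphism $\langle H,F\rangle\to\Z$ vanishing on $H$. Then $G/H$ has a $G$-invariant linear order.
\end{theorem}

Call a group \emph{ample} if it is torsion-free, its ascending chains of cyclic subgroups stabilize, and each of its finitely generated noncyclic subgroups has $b_1\ge2$. Subgroups of ample groups are ample. A torsion-free Kleinian group of infinite covolume is ample, since a finitely generated noncyclic subgroup is either $\Z^2$ or has a compact core with a boundary component of genus at least two. By Theorem \ref{thm:ADS}, if $G$ is ample and $C$ is trivial or maximal cyclic, then $G/C$ has an invariant linear order.

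Now let $G$ act on a set $\Omega$ and on an oriented tree $T$. Suppose that a nonempty subtree $T_x$ is assigned equivariantly to each $x\in\Omega$. Put $\Omega_v=\{x\mid v\in T_x\}$ for a vertex $v$, and $\Omega_e=\Omega_v\cap\Omega_w$ for an edge $e=vw$. Write $G_v$ and $G_e$ for the stabilizers.

\begin{proposition}\label{prop:amalgam}
Suppose that the sets $\Omega_v$ carry an equivariant family of circular orders, which agree on the sets $\Omega_e$. Assume that each $G_v$ is ample, each $\Omega_e$ is nonempty, and the stabilizer in $G_e$ of each cut of $\Omega_e$ is cyclic or trivial. Assume also one of the following:
\begin{enumerate}
\item[(a)] If a nonzero power of $g\in G$ fixes $x\in\Omega$, then $g$ fixes $x$.
\item[(b)] If $g\in G_v$ fixes a cut of $\Omega_v$, and a nonzero power of $g$ fixes an edge $e$ at $v$, then $g$ fixes $e$.
\end{enumerate}
Then $\Omega$ has a $G$-invariant circular order extending all the given orders.
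\end{proposition}

\begin{proof}
We may assume $T$ has an edge. Subdivide each edge at its midpoint, and give the new edges length one. Let $Z_n(u)$ be the set of $x$ with $d(u,T_x)\le n$, where $u$ is a midpoint if $n$ is even and an original vertex if $n$ is odd. Then $Z_0(e)=\Omega_e$ and $Z_1(v)=\Omega_v$. For $n\ge1$, the set $Z_{n+1}(u)$ is the union of the $Z_n(w)$ over the neighbors $w$ of $u$, and any two of these meet exactly in $Z_{n-1}(u)$. We order the sets $Z_{n+1}(u)$ inductively and equivariantly, so as to extend the orders on the $Z_n(w)$. The union of these orders is the one we want.

For a cut $\theta$ of $Z_{n-1}(u)$, let $D_w$ be the linearly ordered set of elements of $Z_n(w)\minus Z_{n-1}(u)$ assigned to $\theta$, and let $L$ be the stabilizer of $\theta$ in $G_u$. By (O1), it suffices to find an $L$-invariant linear order on $\bigsqcup_w D_w$ that extends the order on each $D_w$. We do this for one pair $(u,\theta)$ in each orbit and then translate.

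If $u$ is a midpoint, there are two sets $D_w$, and we put first the one at the initial vertex. Suppose that $u=v$ is an original vertex. Order the $L$-orbits of edges at $v$ arbitrarily, and consider the orbit of an edge $e$. The group $C=L\cap G_e$ fixes a cut of $\Omega_e$, so it is cyclic or trivial. If $C$ is trivial put $C'=C$, and otherwise let $C'$ be a maximal cyclic subgroup of $L$ containing $C$. Since $L/C'$ has an invariant linear order, it is enough to order $C'D_e$ in a $C'$-invariant way. If $C'=C$ there is nothing to do.

Otherwise $C'=\langle r\rangle$ and $C=\langle r^p\rangle$ with $p>1$. Then (b) fails, so (a) holds. Since $rD_e$ is disjoint from $D_e$, it follows that $C$ acts freely on $D_e$. The convex hulls of the $C$-orbits partition $D_e$ into intervals. Given such an interval $J$, choose $x\in J$, and replace $r$ by $r^{-1}$ if necessary so that $x<r^px$. Let $F=[x,r^px)\subset J$. Then $C'J=\bigsqcup_{i\in\Z}r^iF$, and we order this set first by $i$ and then as in $F$. Finally, order the sets $C'J$ as the intervals $J$ are ordered.
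\end{proof}

\subsection{Mirrored manifolds}

\begin{definition}
A \emph{mirrored manifold} is a compact oriented $3$-manifold $N$, each component of which embeds in an integer homology sphere, with a decomposition $\partial N=A\cup V\cup R$ into compact subsurfaces with disjoint interiors. We require $V=\sigma\times I$ for a compact $1$-manifold $\sigma$, with $V\cap A=\sigma\times\partial I$ and $V\cap R=\partial\sigma\times I$. Each component of $R$ is given an orientation, which may point into or out of $N$. The components of $A$ are \emph{mirrors}, and the arcs $\{\mathrm{pt}\}\times I$ in $V$ are \emph{rungs}.
\end{definition}

The prefix $D$ denotes doubling along $A$. We call $N$ \emph{admissible} if it is irreducible, each component contains a mirror, $A$ is $\pi_1$-injective in $N$, and $DV$ is $\pi_1$-injective in $DN$. The last condition says that the annuli of $V$ are $\pi_1$-injective and that no rung is homotopic into $A$ rel endpoints.

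A \emph{surface in $N$} is an oriented, properly embedded surface $F$ such that $\partial F\subset A\cup V$ and $F\cap V$ is a union of rungs. We regard $R$, pushed slightly inward, as such a surface. The \emph{area} of $F$ is
\[
|F|=\#\{\text{rungs of }F\}-2\chi(F)=-\chi(DF).
\]
Area is unchanged by cutting or gluing along circles or rungs. The components of negative area are spheres and disks with at most one rung. If $N$ is admissible, there are no disks with one rung, and the other negative components vanish in $H_2(N,A\cup V)$. Gluing along rungs or homotopically essential circles never creates a negative component.

We call $F$ \emph{essential} if it has no closed or negative components and $DF$ is $\pi_1$-injective in $DN$. In that case $F$ is $\pi_1$-injective, and in the universal cover each lift of $F$ meets each lift of a mirror in a connected or empty set. For $y\in H_2(N,A\cup V)$, let $\|y\|$ be the least area of a surface without negative components representing $y$. A surface realizing this minimum is \emph{minimizing}.

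\begin{lemma}\label{lem:norm}
If $N$ is admissible, then $\|\cdot\|$ extends to a seminorm on $H_2(N,A\cup V;\R)$. Each component of a minimizing surface is essential, or closed, or a null-homologous annulus without rungs.
\end{lemma}

\begin{proof}
The manifold $DN$ is irreducible and $DV$ is incompressible. We claim that $\|y\|$ is the Thurston norm \cite{ThNorm,Sch} of $Dy\in H_2(DN,DV)$. Doubling gives one inequality. For the other, take an incompressible norm-minimizing representative $F'$ of $Dy$, without spheres, whose boundary consists of doubled rungs. Isotope it to meet $A$ minimally. Then neither half of $F'$ has a negative component. Each half represents $y$, and the average of their areas is $-\chi(F')$. This proves the claim.

It follows that the double of a minimizing surface is norm-minimizing. No compression of it can split off a disk, because doubled rungs are essential. So its compressible components are tori, and these are null-homologous by irreducibility.
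\end{proof}

For connected $N$, let $\Omega(N)$ be the set of components of the preimage $\wt A$ of $A$ in the universal cover. For a lift $\wt F$ of a component of a surface $F$, let $\Omega(\wt F)$ be the set of components of $\wt F\cap\wt A$. These are disjoint connected subsets of the boundary of a simply connected oriented surface, so they have a natural circular order.

\begin{definition}
An admissible mirrored manifold is \emph{taut} if $R$ is essential and minimizing. A connected mirrored manifold is \emph{orderable} if $\Omega(N)$ has a $\pi_1(N)$-invariant circular order for which $\Omega(\wt R)\to\Omega(N)$ is an order embedding for every lift $\wt R$ of a component of $R$. We call a disconnected manifold orderable if each component is, and \emph{ample} if each component has ample fundamental group.
\end{definition}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:order}
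Let $N$ be an admissible mirrored manifold with $R=\emptyset$, such that $V$ is disjoint from the torus components of $\partial N$. Then $N$ is orderable.
\end{theorem}

The proof is an induction on a complexity, which we now define. For taut $N$, let $\wh N$ be the double of $DN$ along $DR$. This is an irreducible manifold whose boundary consists of tori. The group $(\Z/2)^2$ acts on it with quotient $N$, and is generated by two reflections whose fixed surfaces $\wh A$ and $\wh R$ lie over $A$ and $R$.

Let $\vol(N)$ be the total volume of the hyperbolic JSJ pieces of $\wh N$, which is proportional to the simplicial volume of $\wh N$. Let $a(N)$ be $-\chi$ of the part of $\wh R$ in these pieces. Define
\[
c(N)=\bigl(\vol(N),-a(N)\bigr),
\]
ordered lexicographically. The possible volumes are well-ordered by the J\o rgensen--Thurston theorem \cite[Chapter 6]{ThNotes}. The integer $a(N)$ is at most a constant times $\vol(N)$, by Miyamoto's bound for manifolds with geodesic boundary \cite{Miy}. Hence the values of $c$ are well-ordered.

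A \emph{cusp mirror} is a mirror that is a torus, or an annulus with both boundary circles in $R$. Let $\wh N^\circ$ be $\wh N$ cut along the tori lying over the cusp mirrors. We call $N$ \emph{simple} if it is connected and taut, and $\wh N^\circ$ is hyperbolic of finite volume. The reflections then act by isometries.

\subsection{Balls}

The hierarchy need not end in products, so the base case has some content. We use the Lucchesi--Younger theorem \cite{LY}: in a planar directed graph, the maximum number of edge-disjoint directed cycles equals the minimum size of a set of edges meeting every directed cycle.

\begin{lemma}\label{lem:ball}
A taut mirrored ball is orderable.
\end{lemma}

\begin{proof}
We may assume $R\neq\emptyset$. All components of $A$, $V$, and $R$ are then disks. Let $\Gamma$ be the planar directed graph whose vertices are the mirrors and whose edges are the rungs of $R$, oriented as $\partial R$. It has no loops. If $\Gamma$ has $m$ edges and $R$ has $f$ components, then $\partial R$ partitions the edges into $f$ directed cycles, and $|R|=m-2f$.

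Let $\nu\ge f$ be the maximum number of edge-disjoint directed cycles. In-degrees equal out-degrees, so a family of $\nu$ cycles uses every edge. Draw such a family on $\partial N$, using chords in the mirrors, and choose it to have the fewest crossings. If two of the curves cross, they cross in at least two mirrors. The oriented smoothing of two such crossings gives two closed directed paths with fewer crossings, and these are cycles by the maximality of $\nu$. Hence the curves are disjoint. They bound disjoint disks, whose union is homologous to $R$ and has area $m-2\nu$. Since $N$ is taut, $\nu=f$.

There is therefore a set of $f$ edges meeting every directed cycle. It contains exactly one edge from each component of $R$. Order the vertices linearly so that all other edges increase. The vertices of each component of $R$ then occur in increasing order around its boundary, as required.
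\end{proof}

\subsection{Cutting along tori, annuli, and rectangles}

\begin{lemma}\label{lem:tori}
Cut $N$ along disjoint incompressible tori in its interior, and declare the new boundary tori to be mirrors. If the result is orderable, so is $N$.
\end{lemma}

\begin{proof}
Take the tree dual to the lifted tori, attach a pendant edge for each element of $\Omega(N)$, and apply Lemma \ref{lem:planar}.
\end{proof}

\begin{lemma}\label{lem:seifert}
If $N$ is connected and Seifert fibered, and $A$ is a union of fibers, then $\Omega(N)$ has an invariant circular order.
\end{lemma}

\begin{proof}
The base orbifold is orientable, because a homology sphere contains no Klein bottle. The elements of $\Omega(N)$ correspond to disjoint connected subsets of the boundary of its universal cover.
\end{proof}

\begin{proposition}\label{prop:jsj}
Let $N$ be connected, taut, and ample, and not a ball. There are finitely many connected, taut, ample manifolds $Q$ with the following properties. For each of them, either $\vol(Q)<\vol(N)$, or $Q$ is simple and $c(Q)=c(N)$. If they are all orderable, then so is $N$.
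\end{proposition}

\begin{proof}
The boundary of $\wh N$ is incompressible. Otherwise its components would be solid tori, and the retraction onto $\pi_1(N)$, which kills a doubled rung, would force $\pi_1(N)=1$.

Choose the JSJ tori of $\wh N$, and the fibrations of the Seifert pieces, to be invariant under the reflections \cite{BS,MS}. Replace any torus fixed by a reflection with two parallel copies. The image $E\subset N$ of these tori consists of tori, annuli whose boundary circles lie in $A$ or $R$, and rectangles whose sides lie alternately in $A$ and $R$. We speak of $AA$, $AR$, and $RR$ annuli.

Let $N'$ be $N$ cut along $E$. Add the copies of the rectangles and $AA$ annuli to $V$, and add the copies of the other components of $E$ to $A$. This makes $N'$ an admissible, ample mirrored manifold. Write $R'$ for $R$ cut along $E$.

\emph{Step 1: $R'$ is minimizing.} Let $F'$ be a surface in $N'$ without negative components, homologous to $R'$. Push $\partial F'$ off the $AR$ annuli. Cap off its trivial circles on the other new mirrors, and discard any negative components that result. None of this increases area.

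Near each component of $E$, the boundary of $F'$ now consists of rungs or essential circles. Their algebraic sum is zero, as it is for $R'$; on a torus it is zero on each side separately. Join them in pairs to get a surface $F$ in $N$ of the same area, without negative components. The class $[F]-[R]$ comes from $H_2(A\cup V\cup E,A\cup V)$. This group is generated by the tori and $AA$ annuli of $E$, which have area zero. Hence $|F|\ge\|[R]\|=|R'|$.

\emph{Step 2: the pieces.} Let $Q$ be a component of $N'$, and put $R_Q=R'\cap Q$.

Suppose that $Q$ lies under hyperbolic pieces. Fixed surfaces in these pieces are totally geodesic, so each component of $R_Q$ has positive area. By Step 1 and Lemma \ref{lem:norm}, $Q$ is taut. If $Q$ meets no $AR$ annulus, then $\wh Q^\circ$ is the union of those pieces. So $Q$ is simple, and either $\vol(Q)<\vol(N)$ or $c(Q)=c(N)$. If $Q$ meets an $AR$ annulus, then $\wh Q^\circ$ is obtained from those pieces by Dehn filling the cusps over such annuli. Dehn filling strictly lowers simplicial volume \cite[Theorem 6.5.6]{ThNotes}, so $\vol(Q)<\vol(N)$. These are the manifolds in the statement.

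Every other $Q$ is fibered by circles or by intervals, compatibly with the decomposition of its boundary. We check that it is orderable.

If $Q$ is fibered by circles, use Lemma \ref{lem:seifert}. Here $R_Q$ consists of annuli, so we need only see that the two sides of each lifted annulus lie in different lifted mirrors. If they did not, $Q$ would be a solid torus bounded by one mirror and one annulus of $R_Q$, both longitudinal. The pieces of $\wh N$ over $Q$ would then be solid tori, or copies of $T^2\times I$ whose ends no reflection exchanges, or else $Q=N$ with $R$ inessential. None of these occurs.

Suppose that $Q$ is an $I$-bundle with horizontal boundary in $A\cup R$, over a surface other than an annulus or M\"obius band. If $|R_Q|>0$, then $[R_Q]\ne0$ by Step 1. This forces $Q$ to be a product whose two ends form $R_Q$ and have parallel orientations, and the natural order on either end will do. If $|R_Q|=0$, then $\Omega(Q)$ has two elements and each lift of $R_Q$ meets both.

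\emph{Step 3: gluing.} Suppose that $N'$ is orderable. By Lemma \ref{lem:tori}, we may assume that $E$ contains no tori. Co-orient $E$, and let $T$ be the tree dual to its lifts. Let $\wt E_R$ be the preimage of the $AR$ and $RR$ annuli. Define
\[
\Omega=\pi_0(\wt A\cup\wt E_R)\ \sqcup\ \{e^-,e^+\mid e\text{ a component of }\wt E_R\},
\]
where the $e^\pm$ are formal symbols. Each strip $e$ meets $\wt A$ in at most one line, so $\Omega(N)\subset\Omega$. Let $T_{e^\pm}$ be the edge $e$. For any other $x$, let $T_x$ be spanned by the lifted pieces that meet $x$. Such an $x$ meets each lift of $E$ in a connected or empty set, and hence does the same for each lifted piece. Thus $\Omega_v$ is a copy of some $\Omega(Q)$, together with the symbols for the strips at $v$.

Fix $v$ and $x\in\Omega(Q)$. The strips of $\wt E_R$ contained in $x$ have maximal cyclic stabilizers in the stabilizer of $x$, so we can order them linearly and equivariantly. Call a strip positive or negative according to the side of it on which $v$ lies. Order $\Omega_v$ by replacing each $x$ with the interval
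\[
\{e^+\mid e\subset x\text{ negative}\}<x<\{e^-\mid e\subset x\}<\{e^+\mid e\subset x\text{ positive}\}.
\]
For a strip $e$ of $\wt E_R$ we have $\Omega_e=\{x,e^-,e^+\}$, and both sides induce this circular order on it. For the other edges, $\Omega_e$ has two elements.

The edge groups are cyclic or trivial. To check hypothesis (b) of Proposition \ref{prop:amalgam}, let $g\in G_v$ fix a cut, and let $g^p\neq1$ fix an edge $e$ at $v$. Then $g^p$ fixes a lifted mirror $x$ meeting $e$. Since $g$ preserves a linear order, it fixes $x$ too. Boundary subgroups of orientable surfaces are closed under taking roots, so $g$ fixes $e$. The proposition now gives an invariant circular order on $\Omega$.

Finally, let $\wt R$ be a lift of a component of $R$. Enlarge $\Omega(\wt R)$ by the two ends of each line $\ell$ of $\wt R\cap\wt E_R$. If $\ell\subset e$, orient $\ell$ as the boundary of the part of $\wt R$ on the positive side of $e$. Send its initial end to $e^-$ and its terminal end to $e^+$. On each piece of $\wt R$ cut along the lifts of $E$, the resulting map to $\Omega$ is an order embedding by construction. Adjacent pieces share two points and lie on opposite sides of them. By (O2), the whole map is an order embedding.
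\end{proof}

\subsection{Cutting along minimizing surfaces}

Let $M$ be an orientable hyperbolic $3$-manifold of finite volume. Let $F\subset M$ be a two-sided, properly embedded, incompressible surface without spheres or disks. The \emph{guts} of $F$ is the pared acylindrical part of $M$ cut along $F$, with its hyperbolic metric with geodesic boundary. Its double is the hyperbolic part of the double of $M$ cut along $F$. Boundary-parallel annuli and tori in $F$ have no effect on the guts.

\begin{theorem}[Agol--Storm--Thurston, Calegari--Freedman--Walker]\label{thm:AST}
The guts of $F$ has volume at most $\vol(M)$. If equality holds, the guts is $M$ cut along a totally geodesic surface $F_0$, and each component of $F$ with $\chi<0$ is properly homotopic to a cover of a component of $F_0$.
\end{theorem}

\noindent The inequality is \cite[Theorem 9.1]{AST}. The case of equality is the refinement in \cite[Theorem 5.5]{CFW}, in the form in which it is used in \cite{Agol,Yos}.

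\begin{proposition}\label{prop:decomp}
Let $N$ be simple and not a ball. There is a taut, ample manifold $N'$, all of whose components have complexity less than $c(N)$, such that $N$ is orderable if $N'$ is.
\end{proposition}

\begin{proof}
Choose a nonzero $\alpha\in H^1(N;\Z)$. We construct manifolds $N_+$ and $N_-$ from $\alpha$ and $-\alpha$, and show that one of them will do.

\emph{Step 1: the surfaces.} Each component of $R$ has positive area, so there are disjoint arcs with endpoints in $A$ cutting $R$ into \emph{triangles}, meaning disks of area one. Let $V'$ be the union of $V$ with thin strips around these arcs, and let $\|\cdot\|'$ be the seminorm on $H_2(N,A\cup V')$.

A surface representing $[R]$ in this group has algebraically no rungs in each new strip. Joining these rungs in pairs gives a surface of the same area with boundary in $A\cup V$. Since $H_2(N,A\cup V)$ injects into $H_2(N,A\cup V')$, we conclude that $\|[R]\|'=|R|$.

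The rest of $\partial N$ consists of disks, so $\alpha$ is dual to the image of some $y\in H_2(N,A\cup V')$. The functions $t\mapsto\|\pm y+t[R]\|'$ are convex, take integer values at integers, and have asymptotic slope $|R|$. They are therefore linear of slope $|R|$ for $t\ge n$, for some integer $n$.

Let $S_\pm$ be a minimizing surface in the class $\pm y+n[R]$. Join oppositely oriented rungs until all rungs in each component of $V'$ point the same way. Then
\begin{equation}\label{eq:add}
\bigl\|2[S_\pm]+[R]\bigr\|'=2|S_\pm|+|R|.
\end{equation}
By the triangle inequality, \eqref{eq:add} remains true if we discard components of $S_\pm$. We discard the closed components, which separate, and the inessential annuli. By Lemma \ref{lem:norm}, $S_\pm$ is now essential, and it is still dual to $\pm\alpha$. We may arrange that $S_+$ and $S_-$ meet $R$ in the same family of arcs $\gamma$, with opposite orientations.

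\emph{Step 2: tautness.} Let $N_\pm$ be $N$ cut along $S_\pm$, and orient both copies of $S_\pm$ as $S_\pm$ is oriented. Each arc of $\gamma$ gives two corners. At one of them the orientations of $S_\pm$ and $R$ fit together, and we smooth it. We thicken the other, the \emph{sharp} corner, to a new rectangle of $V$. This makes $N_\pm$ an admissible mirrored manifold. Its surface $R(N_\pm)$ is assembled from $R$ and two copies of $S_\pm$, and has area $2|S_\pm|+|R|$. The fundamental groups of the components of $N_\pm$ have infinite index in a Kleinian group, so $N_\pm$ is ample.

A surface in $N_\pm$ homologous to $R(N_\pm)$ represents $2[S_\pm]+[R]$ in $H_2(N,A\cup V')$. Hence $R(N_\pm)$ is minimizing, by \eqref{eq:add}. Each piece of $R$ cut along $\gamma$ contains a triangle or has a sharp corner. So any annulus without rungs in $R(N_\pm)$ is a copy of a component of $S_\pm$, and is essential. By Lemma \ref{lem:norm}, $N_\pm$ is taut.

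\emph{Step 3: gluing.} Suppose that $N_+$ is orderable; the case of $N_-$ is the same. Let $T$ be the tree dual to the lifts of $S_+$. Let $\Omega=\Omega(N)$, and let $T_x$ be spanned by the lifted pieces meeting $x$. Since $S_+$ is essential, $\Omega_v$ is the set of lifted mirrors of the piece $v$, and $\Omega_e=\Omega(\wt S)$ for the lift $\wt S$ dual to $e$. On each side, $\wt S$ is part of a lift of $R(N_+)$, so both sides induce the natural order on $\Omega_e$.

If $G_e$ is not cyclic, realize it as a Fuchsian group with $\Omega_e\subset\partial\HH^2$. A cut determines a point or a closed arc of $\partial\HH^2$, so its stabilizer is cyclic or trivial.

Next we check hypothesis (a) of Proposition \ref{prop:amalgam}. After deleting $V$ and the cusp mirrors, the universal cover of $N$ is a convex polyhedron in $\HH^3$. Each $x\in\Omega$ is a parabolic point or a face, and distinct such faces lie in disjoint planes. Suppose that $g^p\ne1$ fixes $x$.
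\begin{itemize}
\item If $x$ is a parabolic point, then $g$ fixes it.
\item If $x$ is a face and $g$ is loxodromic, its axis lies in the planes of both $x$ and $gx$. Hence $gx=x$.
\item If $x$ is a face and $g$ is parabolic, then $g$ stabilizes a lifted annulus of $V$ adjacent to $x$. It fixes both faces adjacent to that lift.
\end{itemize}
We obtain an invariant circular order on $\Omega(N)$. Each piece of $R$ cut along $\gamma$ is part of $R(N_+)$, so (O2) shows that $N$ is orderable.

\emph{Step 4: complexity.} In the double of $N$ along $R$, place $S_+$ in the first copy of $N$ and $S_-$ in the second. At each arc of $\gamma$, the two sharp corners are diagonally opposite. The oriented resolution of $S_+\cup R\cup S_-$ is thus a surface $F$ whose complement is $N_+\cup N_-$, glued along the new rectangles. Doubling along the mirrors gives a surface $DF\subset\wh N$ whose complement is $DN_+\cup DN_-$, glued along incompressible annuli.

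On one side of each such annulus $DR(N_\pm)$ points inward, and on the other it points outward. Hence no disk in $DN_\pm$ has boundary that crosses the annulus once and otherwise lies in $DR(N_\pm)$. An outermost arc argument now shows that $DF$ is incompressible. For the same reason the annuli double to incompressible tori, along which $\wh N_+$ and $\wh N_-$ are glued to form the double of the complement of $DF$.

Consequently the guts of $F^\circ=DF\cap\wh N^\circ$ has volume $\frac12(\vol(N_+)+\vol(N_-))$, and its geodesic boundary has $-\chi=a(N_+)+a(N_-)$. Theorem \ref{thm:AST} gives
\[
\vol(N_+)+\vol(N_-)\le2\vol(N).
\]

Suppose that equality holds, and let $F_0$ be the resulting geodesic surface. Then $a(N_+)+a(N_-)=-2\chi(F_0)$. Every component of the geodesic surface $R^\circ=\wh R\cap\wh N^\circ$ shares a triangle with $F^\circ$. Lift this triangle to $\HH^3$, and consider the lifts of $R^\circ$ and $F^\circ$ containing it. The three corners of the triangle lie on distinct faces or parabolic points. Both lifts are invariant under reflection in those faces, and both have those parabolic points in their limit sets. So the two limit circles share at least three points, and they coincide. Hence $R^\circ\subset F_0$.

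If $F_0$ were equal to $R^\circ$, then $F^\circ$ would have zero intersection number with every loop in the interior of the first copy of $N$. But this intersection number is given by $\alpha$. Thus $F_0$ is larger than $R^\circ$, and $a(N_+)+a(N_-)>2a(N)$.

In either case $c(N_+)+c(N_-)<2c(N)$. So one of $N_\pm$ has complexity less than $c(N)$, and we call it $N'$. Each component of $N'$ has complexity at most $c(N')$, since a component of volume zero has $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
We first show, by induction on $c$, that every connected, taut, ample manifold $N$ is orderable. Balls are covered by Lemma \ref{lem:ball}. For any other $N$, Proposition \ref{prop:jsj} and the inductive hypothesis reduce us to a simple manifold of the same complexity. That manifold is a ball, or else it is orderable by Proposition \ref{prop:decomp} and the inductive hypothesis.

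Now let $N$ be as in the theorem, and cut it along a maximal family of disjoint, non-parallel, non-peripheral incompressible tori. By Lemma \ref{lem:tori} it suffices to treat the pieces, which are taut because $R=\emptyset$. By Thurston's hyperbolization theorem, each piece is Seifert fibered or has hyperbolic interior. A Seifert piece has all of its boundary in $A$, and is orderable by Lemma \ref{lem:seifert}. A hyperbolic piece of infinite volume is ample, and hence orderable. A hyperbolic piece of finite volume has all of its boundary in $A$, so it is simple. Proposition \ref{prop:decomp} reduces it to the ample case.
\end{proof}

\section{Gluing knot complements}

Let $K$ be a nontrivial knot with irreducible exterior in an integer homology sphere, and let $S$ be a minimal genus Seifert surface. Let $N$ be $X_K$ cut along $S$. We take the two copies of $S$ as mirrors, the remaining annulus as $V$, and $R=\emptyset$. Then $N$ satisfies the hypotheses of Theorem \ref{thm:order}.

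Let $T$ be the oriented tree dual to the lifts of $S$. The boundary plane stabilized by $P_K$ determines a coherently oriented line in $T$. Let $\xi$ be its positive end, which is fixed by $P_K$.

\begin{lemma}\label{lem:fibered}
If $G_K$ fixes $\xi$, then $K$ is fibered.
\end{lemma}

\begin{proof}
There is one orbit of edges, so every edge points toward $\xi$. Each vertex then has exactly one outgoing edge. Hence the inclusion of one copy of $S$ into $N$ is an isomorphism on $\pi_1$, and $N\cong S\times I$ by \cite[Theorem 10.2]{Hem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
The edges at a vertex of $T$ correspond to the elements of $\Omega(N)$. By Theorem \ref{thm:order} and Lemma \ref{lem:planar}, $G_K$ preserves a circular order on the set $\Omega$ of oriented edges and ends of $T$. Since $X_K$ is aspherical, $H^2(G_K;\Z)=H^2(X_K;\Z)=0$. So the action lifts to an action $\rho$ on the linearly ordered set $\wt\Omega$ of (O3). Choose a preimage $\wt\xi$ of $\xi$.

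The group $\pi_1(S)$ fixes an oriented edge. On this group, $\rho$ differs from the canonical lift by a homomorphism to $\langle z\rangle$. The longitude $\lambda$ is a product of commutators in $\pi_1(S)$, so $\rho(\lambda)$ has a fixed point. Only one lift of $\lambda$ has fixed points, so $\rho(\lambda)$ fixes $\wt\xi$.

We also have $\rho(\mu)\wt\xi=z^k\wt\xi$ for some $k$. Multiply $\rho$ by the homomorphism $G_K\to\langle z\rangle$ taking $\mu$ to $z^{-k}$. This does not change $\rho(\lambda)$, and now $P_K$ fixes $\wt\xi$.

Let $H$ be the stabilizer of $\wt\xi$. It is a proper subgroup by Lemma \ref{lem:fibered}, and $G_K/H$ has an invariant linear order. The group $G_K$ is left-orderable because $b_1(X_K)>0$ \cite{BRW}, and so $H$ is too. Thus $H$ is convex in a left order on $G_K$.

Now suppose that $K$ is hyperbolic. The index of $H$ is infinite, since a finite linear order has no nontrivial automorphisms. A finitely generated group $L$ with $P_K\subsetneq L\le H$ is therefore a nonelementary Kleinian group of infinite covolume with a rank two cusp. Its compact core has one boundary component that is a torus and another of genus at least two. Hence $b_1(L)\ge3$, and some nonzero homomorphism $L\to\Z$ vanishes on $P_K$. By Theorem \ref{thm:ADS}, $H/P_K$ has an invariant linear order. So does $G_K/P_K$, which makes $P_K$ convex in a left order.
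\end{proof}

The next argument is a case of the ordering of trees by Dicks and \v{S}uni\'c \cite{DS}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write the fundamental group as $G=G_1*_PG_2$, with $P\cong\Z^2$. By Theorem \ref{thm:convex}, each $G_i/P$ has an invariant linear order. So the edges at each vertex of the Bass--Serre tree are linearly ordered, equivariantly. Attach a pendant edge at each vertex, declare it to be least, and apply Lemma \ref{lem:planar}.

This gives an action of $G$ on a circularly ordered set $\Omega$, in which each $G_i$ fixes a pendant edge. By (O3), the canonical lifts of $G_1$ and $G_2$ agree on $P$. They therefore define an action of $G$ on $\wt\Omega$. The stabilizer of a preimage of an original edge is a subgroup of $\Z^2$, so $G$ is left-orderable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tri}]
The Epstein--Penner decomposition \cite{EP} gives an invariant tiling of $\HH^3$ by convex ideal polyhedra. Its vertex set is $G_K/P_K$, which has an invariant linear order by Theorem \ref{thm:convex}. As in \cite{LST}, triangulate each face by coning from its least vertex. Then triangulate each polyhedron by coning its least vertex to the triangles in the faces not containing that vertex. The result is invariant and agrees across faces, and no tetrahedron is flat.
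\end{proof}

\section{Examples}

The knot $5_2$ shows why we work with circular orders. Its Seifert surface is a plumbing of a Hopf band and a band with two full twists. So $N$ is obtained by attaching a product one-handle to a solid torus, in which each of the two mirrors winds twice. The core of this solid torus rotates four lifted mirrors by a half turn. Thus $\Omega(N)$ has no invariant linear order, and a linear order appears only after lifting over the whole knot exterior. Theorem \ref{thm:main} applies to every gluing of two copies of this exterior. The first homology of the result is cyclic of order equal to the distance between $h(\lambda)$ and $\lambda$, which can be arbitrarily large.

The conclusions can fail for fibered knots. The trefoil group is $\langle a,b\mid a^2=b^3\rangle$, and its peripheral subgroup is generated by $\mu=b^{-1}a$ and the central element $f=a^2$. A convex subgroup containing $f$ contains its roots $a$ and $b$, so Theorem \ref{thm:convex} fails for the trefoil.

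Next, glue two trefoil exteriors so that $\mu_1=f_2$ and $\mu_2=f_1$, obtaining one of the manifolds of Motegi \cite{Mot}. Given a left order, write $|g|=\max(g,g^{-1})$. The elements $a$ and $b$ lie strictly between $1$ and the central element $f$, and it follows that $|\mu|<|f|$ in every left order on the trefoil group. A left order on the glued group would give
\[
|\mu_1|<|f_1|=|\mu_2|<|f_2|=|\mu_1|,
\]
so there is none.

\section{Future Directions}

We have not proved Conjecture \ref{conj:glue} when one of the knots is fibered, or when one is a satellite. The proof of Theorem \ref{thm:main} works for any two manifolds with incompressible torus boundary whose peripheral subgroups can be made convex, but it needs this on both sides. If the second knot is a trefoil, its peripheral subgroup is cofinal in every order. The gluing criterion of \cite{BC} then asks for an order on the first knot group all of whose conjugates detect one prescribed slope. Theorem \ref{thm:convex} lets us prescribe the slope for a single order, but it gives no such control over the conjugates.

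Conjecture \ref{conj:L} also predicts that every nontrivial surgery on a non-fibered hyperbolic knot in $S^3$ has left-orderable fundamental group. In the action constructed above, each peripheral element fixes a point, whereas a surgery requires one of them to act trivially. It would be interesting to know whether the action can be deformed to achieve this for every slope but the meridian.

\end{document}
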